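\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cs}{\mathcal S}
\newcommand{\cf}{\mathcal F}
\newcommand{\cx}{\mathcal X}
\newcommand{\w}{\wedge}
\newcommand{\LL}{\bm L}
\newcommand{\RR}{\bm R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\bar}{\overline}

\begin{document}

\title[Boundedness of the Leray transform]{The Leray transform: boundedness, pinched curvature and affine limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

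\begin{abstract}
We determine the convex domains in $\C^n$, $n\ge2$, whose Leray transform is bounded on $L^p$. The domains need not be smooth, strictly convex or bounded. The criterion is a pinching condition on a projective curvature invariant, and it also applies to strictly $\C$-linearly convex domains of class $C^{1,1}$. When it fails, no measure and no exponent $1<p<\infty$ gives a bounded operator. When it holds, the measures that do are exactly those given by Muckenhoupt weights. On convex domains, the norm with respect to the preferred measure is bounded in terms of the dimension and the pinching constant alone.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $\Omega\subset\C^n$ be a convex domain with $C^2$ boundary $\cs$ and defining function $\rho$. Its Leray transform sends a function $f$ on $\cs$ to the holomorphic function
\begin{equation}\label{E:Leray}
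\LL f(z)=\frac1{(2\pi i)^n}\int_{\cs}f(\zeta)\,
\frac{\partial\rho(\zeta)\w(\bar\partial\partial\rho(\zeta))^{n-1}}{\langle\partial\rho(\zeta),\zeta-z\rangle^n},\qquad z\in\Omega .
\end{equation}
For $n=1$ this is the Cauchy transform, and David \cite{Dav84}, following Calder\'on and Coifman--McIntosh--Meyer, characterized the curves on which it is bounded on $L^2$. This paper treats the corresponding problem for $n\ge2$.

Lanzani and Stein \cite{LanSte14} proved that $\LL$ is bounded on $L^p$ when $\Omega$ is bounded, of class $C^{1,1}$ and strongly $\C$-linearly convex. If either of the last two hypotheses is dropped there are counterexamples \cite{BarLan09,LanSte19}, but neither hypothesis is necessary. This is seen on the complex ellipsoids of Hansson \cite{Han99} and the Reinhardt domains of Barrett and Lanzani \cite{BarLan09}; see also Chatterjee \cite{Cha24}. It is also seen on the unbounded models of Barrett and Edholm \cite{BarEdh20,BarEdh24}, among them $M_\gamma=\{\im\zeta_2=|\zeta_1|^\gamma\}$, $\gamma>1$. For Barrett's preferred measure $\nu$, Edholm and Shelah \cite{EdhShe24} found that
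\begin{equation}\label{E:ES}
\norm{\LL}_{L^2(M_\gamma,\nu)}=\varphi^{-1/4},\qquad \varphi=4(\gamma-1)/\gamma^2,
\end{equation}
where $\varphi$ is the value on $M_\gamma$ of a projective invariant from \cite{Bar16}. These works rely on explicit formulas or symmetries. We show that the same invariant governs $\LL$ on every convex domain.

Throughout, $n\ge2$ and $m=n-1$. Let $\cx$ be the set of convex domains in $\C^n$ containing no complex line. A domain $\Omega$ with boundary $\cs$ is \emph{admissible} if it is of one of two types:
\begin{itemize}
\item[(I)] $\Omega\in\cx$;
\item[(II)] $\Omega$ is bounded, of class $C^{1,1}$, and each complex tangent hyperplane meets $\bar\Omega$ only at its point of tangency.
\end{itemize}

\subsection{Three measures}\label{SS:measures}

Let $N=N(\Omega)$ be the set of pairs $(\zeta,\xi)$, where $\zeta\in\cs$ and $\xi$ is a complex linear functional of norm one whose real part is an outer conormal at $\zeta$. This is a Lipschitz manifold, and the projection $\pi:N\to\cs$ is a homeomorphism if $\cs$ is $C^1$. Put $\theta=\im\sum\xi_j\,d\zeta_j$, $\omega_\zeta=\frac i2\sum d\zeta_j\w d\bar\zeta_j$ and $\omega_\xi=\frac i2\sum d\bar\xi_j\w d\xi_j$. The forms
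\[
\alpha=\frac{\theta\w\omega_\zeta^m}{m!},\qquad
\lambda=\frac{\theta\w(d\theta/2)^m}{m!},\qquad
\alpha^*=\frac{\theta\w\omega_\xi^m}{m!}
\]
define non-negative Radon measures on $N$. Here $\alpha$ is surface area, $\lambda$ is the Leray--Levi measure, and $\alpha^*$ measures the area of the dual hypersurface. Formula \eqref{E:Leray} becomes
\begin{equation}\label{E:LerayN}
\LL f(z)=c_n\int_N\frac{f\,d\lambda}{\xi(\zeta-z)^n},\qquad c_n=\frac{m!}{2\pi^n},
\end{equation}
and we take this as the definition for every admissible domain.

We call $\Omega$ \emph{$K$-pinched} if
\begin{equation}\label{E:pinched}
\lambda(E)^2\le K^2\,\alpha(E)\,\alpha^*(E)\qquad\text{for all bounded Borel sets }E\subset N,
\end{equation}
and \emph{pinched} if this holds for some $K$. It is equivalent to require the same inequality for the densities with respect to a dominating measure.

Suppose $\cs$ is $C^{1,1}$. Let $A$ be the second fundamental form on the complex tangent space and $A_c$ its Hermitian part, the Levi form. Then $\lambda=(\det_\C A_c)\,\alpha$ and $\alpha^*=(\det_\R A)\,\alpha$. So \eqref{E:pinched} says that, almost everywhere where $A_c>0$,
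\[
\varphi:=\frac{\det_\R A}{(\det_\C A_c)^2}=\prod_{j=1}^m(1-\beta_j^2)\ge K^{-2}.
\]
The $\beta_j\in[0,1]$ are the singular values of $A-A_c$ relative to $A_c$, and $\varphi$ is the invariant of \cite[Section 5]{Bar16}. In $\C^2$, pinching means that the two eigenvalues of $A$ have bounded ratio. Their sizes are unrestricted.

\subsection{The boundedness theorem}\label{SS:main}

Let $\mu$ be a Radon measure on $N$ with $\lambda\ll\mu$, as is needed for \eqref{E:LerayN} to make sense on $L^p(\mu)$. Following \cite{LanSte19}, we test $\LL$ only where the integral is non-singular. We say that $\LL$ is \emph{bounded off the diagonal} on $L^p(\mu)$, with bound $M$, if
\[
\norm{\LL f}_{L^p(E',\mu)}\le M\norm{f}_{L^p(\mu)}
\]
for all bounded Borel $f$ supported in a compact set $E\subset N$. Here $E'$ is the part of $N$ over the points $z\in\cs$ with $\xi(\zeta-z)\ne0$ for all $(\zeta,\xi)\in E$. Any bounded realization of $\LL$ on $L^p(\mu)$ has this property.

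An \emph{affine limit} of $\Omega$ is a domain in $\cx$ which is a limit of complex affine images of $\Omega$; see Section \ref{SS:limits}.

\begin{theorem}\label{T:main}
For an admissible domain $\Omega$ the following are equivalent.
\begin{itemize}
\item[$(a)$] $\LL$ is bounded off the diagonal on $L^p(\mu)$ for some $1<p<\infty$ and some $\mu$.
\item[$(b)$] $\Omega$ is pinched.
\item[$(c)$] No affine limit of $\Omega$ contains a real affine $2$-plane.
\item[$(d)$] There is a measure $\mu$, with continuous positive density with respect to $\lambda$, such that the boundary values of $\LL$ define a bounded projection on $L^p(\mu)$ for every $1<p<\infty$.
\end{itemize}
If $\Omega$ is bounded, one can take $\mu=\lambda$ in $(d)$.
\end{theorem}

Strongly $\C$-linearly convex $C^{1,1}$ domains are pinched, so this contains the theorem of \cite{LanSte14}. Section \ref{SS:examples} gives further examples.

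\begin{remark}
If $\cs$ is not $C^1$, it matters that $f$ may depend on $\xi$, as the kernel does. The polydisc is not pinched, although on functions of $\zeta$ alone its Leray transform is the Cauchy integral of the torus. For pinched domains $\pi$ is injective off a $\lambda$-null set, and the distinction disappears. \hfill$\lozenge$
\end{remark}

\subsection{Weights and the preferred measure}\label{SS:weights}

On a pinched domain we construct an inward transversal vector field $v$ along $\cs$, and set
\begin{equation}\label{E:gauge}
\lambda_v=|\xi(v)|^{-n}\lambda,\qquad \alpha_v=|\xi(v)|\,\alpha,\qquad \alpha^*_v=|\xi(v)|^{-2n-1}\alpha^*.
\end{equation}
If $\Omega$ is bounded then $|\xi(v)|$ is bounded above and below. If $\Omega$ is unbounded then $v$ is constant. The \emph{preferred measure} of \cite{Bar16} is, up to a constant factor,
\[
\nu=\Big(\frac{d\alpha/d\lambda}{d\alpha^*/d\lambda}\Big)^{\frac n{2n+2}}\lambda ,
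\]
where the derivatives are those of the absolutely continuous parts.

\begin{theorem}\label{T:weights}
Let $\Omega$ be admissible and pinched.
\begin{itemize}
\item[$(a)$] The function $d(x,\zeta)=|\xi(\zeta-x)/\xi(v(\zeta))|$ is a quasi-metric on $\cs$. Its balls satisfy $\lambda_v(B(\zeta,r))\approx r^n$ for $r$ up to the diameter of $\cs$.
\item[$(b)$] Let $1<p<\infty$, and let $\mu$ be a Radon measure on $\cs$ with $\lambda\ll\mu$. Then $\LL$ is bounded on $L^p(\mu)$ if and only if $\mu=u\lambda_v$ with $u\in A_p(\cs,d,\lambda_v)$.
\item[$(c)$] The measures $\alpha$ and $\lambda$ have the same null sets, and $\LL$ is bounded on $L^2(\alpha_v)$ and on $L^2(\nu)$.
\end{itemize}
\end{theorem}

In particular, on a bounded admissible $C^{1,1}$ domain, $\LL$ is bounded on $L^2$ of surface measure if and only if $\Omega$ is pinched. The next theorem shows that the identity \eqref{E:ES} persists, as a pair of estimates, on all convex domains.

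\begin{theorem}\label{T:uniform}
Let $\Omega\in\cx$.
\begin{itemize}
\item[$(a)$] If $\Omega$ is $K$-pinched, then $\norm{\LL}_{L^2(\nu)}\le C(n,K)$.
\item[$(b)$] If $\LL$ is bounded off the diagonal on some $L^p(\mu)$, $1<p<\infty$, with bound $M$, then $\Omega$ is $K(n,p,M)$-pinched.
\end{itemize}
\end{theorem}

The constants come from compactness and are not explicit. We make no claim about exact values, such as the essential norm conjectured in \cite{BarEdh20}, or about non-convex domains other than those of type (II).

Our use of affine rescaling follows Frankel \cite{Fra91}. The study of a domain through the degenerations of its affine limits follows Zimmer \cite{Zim16} and, in real projective geometry, Benoist \cite{Ben03}. Scaling also underlies the counterexamples in \cite{LanSte19}, and the norms in Section \ref{S:quasi} play the role of McNeal's polydiscs \cite{McN94}. For $\{\im z_2>f(z_1)\}$, pinching is essentially the quasiconformality of $\nabla f$, a condition studied by Kovalev and Maldonado \cite{KovMal05}. The analogy between $\beta_1$ and a Beltrami coefficient is pointed out in \cite{Bar16}.

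The paper is organized as follows. Section \ref{S:background} sets up affine limits. Section \ref{S:necessity} shows that either pinching or boundedness excludes real $2$-planes from these limits. Sections \ref{S:flat-free} and \ref{S:quasi} derive the boundary geometry from this exclusion. Section \ref{S:bounded} completes the proofs, and Section \ref{S:consequences} treats Hardy space duality and examples.

\section{The Leray transform and affine limits}\label{S:background}

\subsection{Invariance and reproduction}

Let $T$ be a complex affine automorphism with linear part $T'$. Put $J=|\det T'|^2$ and $g=|\xi\circ T'^{-1}|$. Then $(\zeta,\xi)\mapsto(T\zeta,g^{-1}\xi\circ T'^{-1})$ maps $N(\Omega)$ onto $N(T\Omega)$, and the three measures of $T\Omega$ pull back to
\begin{equation}\label{E:transformation}
Jg\,\alpha,\qquad g^{-n}\lambda,\qquad J^{-1}g^{-2n-1}\alpha^*.
\end{equation}
On a $C^{1,1}$ boundary this follows because $A$ is divided by $g$, while $T'$ has real Jacobian $Jg^2$ on the complex tangent space. General convex domains are handled by smooth approximation and Lemma \ref{L:limits}$(b)$ below. Hence $\LL$ and the pinching constant are affinely invariant, and $\nu$ changes by a constant factor.

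If $\Omega$ is bounded and admissible, the Cauchy--Fantappi\`e formula gives
\begin{equation}\label{E:CF}
\LL F=F\quad\text{in }\Omega,\qquad\text{for $F$ holomorphic near }\bar\Omega.
\end{equation}
See \cite[Chapter IV]{Ran86} for smooth data and \cite{LanSte14} for Lipschitz generating forms. General convex bodies again follow by approximation. Finally, an admissible domain meets each complex line in a connected set; for type (II) see \cite[Section 2.5]{APS04}.

\subsection{Normalization and limits}\label{SS:limits}

For $q\in\Omega$ define
\[
\norm X_q=\sup_{(\zeta,\xi)\in N}\frac{|\xi(X)|}{|\xi(\zeta-q)|}.
\]
This is a complex norm, and $\norm X_q<1$ exactly when $q+\bar\D X\subset\Omega$, where $\D$ is the unit disc. Write $\norm\cdot_q^*$ for the dual norm. If an affine function $\ell$ has no zero in $\Omega$, its linear part $\ell'$ satisfies $\norm{\ell'}^*_q\le|\ell(q)|$.

A domain is \emph{normalized} if it contains $0$ and $|X|/\sqrt n\le\norm X_0\le|X|$. By John's theorem, each $q\in\Omega$ is sent to $0$ by an affine map $T$ with $T\Omega$ normalized. We call this \emph{normalizing at $q$}. We write $\Omega_j\to D$ for local Hausdorff convergence of the closures.

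Suppose $\Omega$ is of type (II), with a $C^{1,1}$ defining function $\rho$ satisfying $|\nabla\rho|=1$ on $\cs$. Given $x\in\bar\Omega$ and $(\zeta,\xi)\in N$, let $x^*$ be the orthogonal projection of $x$ on the complex tangent hyperplane at $\zeta$. Then $\rho(x^*)\ge0\ge\rho(x)$. Integrating $d\rho$ from $x$ to $x^*$ gives
\begin{equation}\label{E:almost-convex}
\re\xi(x-\zeta)\le C\,|x-\zeta|\,|\xi(x-\zeta)|.
\end{equation}

\begin{lemma}\label{L:limits}
Let $\Omega_j$ be a sequence in $\cx$, or let $\Omega_j=T_j\Omega$ with $\Omega$ of type {\rm(II)} and $\norm{T_j'^{-1}}\to0$.
\begin{itemize}
\item[$(a)$] If the $\Omega_j$ are normalized, a subsequence converges to some $D\in\cx$.
\item[$(b)$] Suppose $\Omega_j\to D\in\cx$. Then each compact subset of $D$ eventually lies in $\Omega_j$, limits of points of $N(\Omega_j)$ lie in $N(D)$, and the measures $\alpha,\lambda,\alpha^*$ of $\Omega_j$ converge vaguely to those of $D$.
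\end{itemize}
Moreover, if $\Omega$ is of type {\rm(II)} and $T_j$ normalizes it at points $q_j$ tending to $\cs$, then $\norm{T_j'^{-1}}\to0$.
\end{lemma}

\begin{proof}
In both cases there are $\epsilon_j\to0$ with
\[
\re\xi(x-\zeta)\le\epsilon_j|x-\zeta|^2\qquad\text{for }x\in\bar\Omega_j,\ (\zeta,\xi)\in N(\Omega_j);
\]
for type (II) this follows from \eqref{E:almost-convex}. So a limit of the sets $\bar\Omega_j$ has a supporting half-space at each limit of boundary points, in particular at each of its own boundary points. If it has interior it is therefore convex, and the first two assertions of $(b)$ follow. In $(a)$ the limit contains the unit ball, and any disc $\bar\D X$ in its interior has $|X|\le\sqrt n$. This proves $(a)$.

By \cite[Theorem 4.18]{Fed59}, the reach of $\bar\Omega_j$ tends to infinity. Let $\delta_j$ be the distance to $\bar\Omega_j$. Let $\Psi_j(y)\in N(\Omega_j)$ consist of the point nearest to $y$ and the conormal pointing to $y$. On $\{1<\delta_j<2\}$ the $\Psi_j$ are uniformly Lipschitz, and they converge locally uniformly to the corresponding map for $D$. If $\chi\in C_c(1,2)$ has integral one and $\omega$ is a compactly supported $(2n-1)$-form, then
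\[
\int_{N(\Omega_j)}\omega=\int_{\C^n}\chi(\delta_j)\,d\delta_j\w\Psi_j^*\omega.
\]
Weak continuity of Jacobian minors now gives the convergence of the measures.

For the last statement, suppose $q_j\to\zeta\in\cs$, $\norm{X_j}_{q_j}<1$ and $X_j\to X$. If $\xi$ is the conormal at $\zeta$, then $|\xi(X_j)|\le|\xi(\zeta-q_j)|\to0$. Thus $\zeta+X$ lies in $\bar\Omega$ and in the complex tangent hyperplane, so $X=0$.
\end{proof}

The \emph{affine limits} of $\Omega$ are the limits in $\cx$ of sequences $T_j\Omega$, where for type (II) we require $\norm{T_j'^{-1}}\to0$. A \emph{closed family} is an affinely invariant subset of $\cx$ that is closed under limits in $\cx$. By a diagonal argument, the affine limits of $\Omega$ form a closed family. A closed family is \emph{flat-free} if no member contains a real affine $2$-plane. Recall that a convex domain containing a real line is invariant under translation along that line.

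\begin{lemma}\label{L:support}
If $D\in\cx$, then $\pi(\operatorname{supp}\lambda)$ lies in no complex hyperplane.
\end{lemma}

\begin{proof}
There are $n$ independent conormals, so we may assume $D\subset\{\re z_j>0\text{ for all }j\}$. Suppose an affine function $\ell\not\equiv0$ vanishes on $\pi(\operatorname{supp}\lambda)$. The function $F=\ell\prod(1+z_j)^{-2}$ tends to zero at infinity in $\bar D$. Apply \eqref{E:CF} to $F^k$ on $D\cap\{|z|<R\}$, take $k$-th roots and let $k\to\infty$. This bounds $|F(z)|$ by the supremum of $|F|$ on $\bar D\cap\{|\zeta|=R\}$. Letting $R\to\infty$ gives $F\equiv0$, a contradiction.
\end{proof}

\section{Real planes as an obstruction}\label{S:necessity}

In this section $\Omega_j\to D\in\cx$ is a sequence as in Lemma \ref{L:limits}. If $D$ contains a real $2$-plane with direction $V$, then $\re\xi=0$ on $V$ for every $(\zeta,\xi)\in N(D)$. Hence
\begin{equation}\label{E:kernel}
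V\cap\ker\xi\ne\{0\}.
\end{equation}

\begin{proposition}\label{P:pinched-flat}
If each $\Omega_j$ is $K$-pinched, then $D$ is $K$-pinched and contains no real $2$-plane.
\end{proposition}

\begin{proof}
Condition \eqref{E:pinched} is equivalent to $2\lambda\le K(h\alpha+h^{-1}\alpha^*)$ for all constants $h>0$, so it passes to the limit. If $D+V=D$, then by \eqref{E:kernel} almost every tangent space of $N(D)$ contains a vector $(X,0)\neq0$ with $\xi(X)=0$. This vector annihilates $\theta\w\omega_\xi^m$, so $\alpha^*=0$. Then $\lambda=0$, contrary to Lemma \ref{L:support}.
\end{proof}

\begin{proposition}\label{P:bounded-flat}
Fix $1<p<\infty$ and $M$. Suppose that the Leray transform of each $\Omega_j$ is bounded off the diagonal on some $L^p(\mu_j)$, with bound $M$. Then $D$ contains no real $2$-plane.
\end{proposition}

\begin{proof}
Suppose $D+V=D$, with $V$ of real dimension two. By Lemma \ref{L:support} there are points $x_0,\dots,x_n\in\pi(\operatorname{supp}\lambda_D)$ lying in no complex hyperplane. Choose $\epsilon>0$ so that every complex hyperplane is at distance greater than $4n\epsilon$ from one of them. Put
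\[
U(x)=\{(\zeta,\xi):|\zeta-x|<\epsilon\},\qquad G(x)=\{(\zeta,\xi):|\xi(\zeta-x)|>4n\epsilon\}.
\]
For each $y$, the sets $G(x_0+y),\dots,G(x_n+y)$ cover all pairs $(\zeta,\xi)$.

\emph{Step 1: a testing inequality.} If $|z-x|<\epsilon$ and $(\zeta,\xi)\in G(x)$, then $\xi(\zeta-z)/\xi(\zeta-x)$ is within $1/(4n)$ of $1$. Its $(-n)$-th power therefore has real part at least $1/2$. Let $f\ge0$ be bounded with compact support in $G(x)$, and apply the hypothesis to $f\,\xi(\zeta-x)^n/|\xi(\zeta-x)|^n$. We get
\[
\mu_j(U(x))^{1/p}\int f\,|\xi(\zeta-x)|^{-n}\,d\lambda_j\le CM\norm f_{L^p(\mu_j)}.
\]
Write $\lambda_j=h_j\mu_j$ and $\mu_j'=h_j^{p'}\mu_j$, where $p'$ is conjugate to $p$. By duality,
\begin{equation}\label{E:testing}
\mu_j(U(x))^{p'/p}\int_{G(x)}|\xi(\zeta-x)|^{-np'}\,d\mu_j'\le (CM)^{p'}.
\end{equation}
H\"older's inequality gives $\lambda_j(U(x))^{p'}\le\mu_j(U(x))^{p'/p}\mu'_j(U(x))$.

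\emph{Step 2: passage to the limit.} The measure $\lambda_D$ is invariant under $V$. So there is $c>0$ such that, for each $y\in V$, we have $\lambda_j(U(x_i+y))\ge c$ for all $i$ and all large $j$. In particular \eqref{E:testing} shows that $\mu_j'$ is locally finite for large $j$. Fix $R_0\ge1$ so that $Z=\{(\zeta,\xi):|\zeta|\le R_0\}$ contains every $U(x_i)$. Summing over $i$ gives, for $y\in V$ and large $j$,
\begin{equation}\label{E:averaged}
\int\big(1+|\xi(\zeta-y)|\big)^{-np'}d\mu'_j\le C\mu'_j(Z+y),
\end{equation}
with $C$ independent of $y$ and $j$. Multiply $\mu_j'$ by a constant so that $\mu_j'(Z)=1$. The case $y=0$ shows that $\int(1+|\zeta|)^{-np'}d\mu_j'\le C$. A subsequence therefore converges vaguely to a measure $\mu'$ on $N(D)$ obeying the same bound. Since $Z+y$ is compact, $\mu'(Z)\ge1$ and $\mu'$ satisfies \eqref{E:averaged} for every $y\in V$.

\emph{Step 3: averaging over $V$.} For $R\ge R_0$ put $\psi(x)=(1+|x|/R)^{-np'}$ and
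\[
I=\int_{Z+V}\psi(\zeta)\,d\mu',\qquad\text{so that}\qquad 0<I<\infty .
\]
Multiply \eqref{E:averaged} for $\mu'$ by $\psi(y)$ and integrate over $y\in V$. By Tonelli's theorem the right side is at most $CI$.

For the left side, take $(\zeta,\xi)\in N(D)$ with $|\zeta-y_0|\le R_0$ for some $y_0\in V$. By \eqref{E:kernel} there is a rectangle in $V$, centered at $y_0$ and with sides $2R$ and $2$, on which $|\xi(\zeta-y)|\le R_0+1$. On this rectangle $\psi(y)\ge c\psi(\zeta)$. Hence the left side is at least $cRI$. Neither constant depends on $R$, and this is impossible for large $R$.
\end{proof}

\section{Flat-free families}\label{S:flat-free}

Fix a flat-free closed family $\cf$. By normalizing at $q$ and using Lemma \ref{L:limits}, we find $R>0$ such that
\begin{equation}\label{E:no-disc}
q+\{Y\in V:\norm Y_q<R\}\not\subset D
\end{equation}
for all $D\in\cf$, $q\in D$ and real $2$-dimensional subspaces $V$.

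\subsection{Strictness and smoothness}

\begin{lemma}\label{L:line}
Suppose $D\in\cf$ contains a real line with direction $e$.
\begin{itemize}
\item[$(a)$] If $\ell$ is a non-constant complex affine function with $\ell'(e)=0$, then $\ell(D)=\C$.
\item[$(b)$] Each complex line with direction $e$ meets $D$ in a half-plane.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ Otherwise the convex domain $\ell(D)$ has a boundary point at which its boundary is differentiable. After an affine change of $\ell$, the set $\ell(D)$ lies in the upper half-plane and contains the two points $\pm Rt+it$ for some $t>0$. Let $q\pm X\in D$ be preimages of these points. Since $\ell(q)=it$ and $\ell\neq0$ on $D$, we have $\norm{aX+se}_q\ge|a|R$ for real $a,s$. But $D\supset q+(-1,1)X+\R e$. This contradicts \eqref{E:no-disc} for the real span of $X$ and $e$.

$(b)$ Take $e=(1,0,\dots,0)$. By $(a)$, the projection of $D$ along $\C e$ lies in no half-space, so it is all of $\C^m$. Thus $D=\{f(z')<\im z_1<g(z')\}$, with $f$ convex or $\equiv-\infty$, and $g$ concave or $\equiv+\infty$. If both were finite, the negative convex function $f-g$ would be constant. Then $f$ and $g$ would be affine, and $D$ would contain a complex line. They are not both infinite either, so exactly one is finite.
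\end{proof}

\begin{proposition}\label{P:strict}
Let $D\in\cf$.
\begin{itemize}
\item[$(a)$] A complex line disjoint from $D$ meets $\bar D$ in at most one point.
\item[$(b)$] Each boundary point lies on exactly one complex hyperplane disjoint from $D$.
\end{itemize}
\end{proposition}

\begin{proof}
$(a)$ Suppose such a line meets $\bar D$ in a set $F$ with more than one point. By the Hahn--Banach theorem there is an affine function $\ell$ that vanishes on the line and has no zero in $D$. The closed convex set $F$ is not the whole line. So there are a bounded sequence $\zeta_j$ and vectors $e_j$ with
\[
\zeta_j\pm e_j\in F,\qquad \zeta_j+j^{-1}\bar\D e_j\not\subset F.
\]
Indeed, use a fixed segment if $F$ has no interior in the line, and otherwise use chords near a point where its boundary is differentiable.

Fix $q\in D$ and put $q_j=(1-t_j)\zeta_j+t_jq$, with $0<t_j<1/2$ so small that $\norm{e_j}_{q_j}\ge j$. By convexity, $q_j\pm e_j/2\in D$ and $\norm{q_j-\zeta_j}_{q_j}\le C$. Normalize at $q_j$ and pass to a limit $D'\in\cf$. The segments $q_j+[-\frac12,\frac12]e_j$ converge to a real line in $D'$. The functions $\ell/\ell(q_j)$ converge to an affine function which is constant on that line, equals $1$ at $0$ and vanishes at the limit of the $\zeta_j$. It has no zero in $D'$, by Hurwitz's theorem. This contradicts Lemma \ref{L:line}$(a)$.

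$(b)$ Suppose two such hyperplanes pass through the boundary point $0$. Choose a complex $2$-plane $P\ni0$ that meets $D$ and cuts these hyperplanes in distinct lines. The open convex cone $Q=\bigcup_{t>0}t^{-1}(D\cap P)$ misses both lines, so it contains no complex line. Fix $q\in D\cap P$. Then $t\norm X_{tq}\approx|X|$ on $P$ as $t\to0$. Normalizing at $tq$ and passing to a limit, we see that $Q$ is affinely equivalent to a two-dimensional slice of a member of $\cf$.

The complex lines through $0$ that meet $Q$ form a non-empty proper open subset of $\C\mathbb P^1$. A line on the boundary of this subset misses $Q$ and contains a ray of $\bar Q$. This contradicts $(a)$.
\end{proof}

\emph{From here until Section \ref{SS:proofs} we assume one of the following.} Either $\Omega\in\cf$, and constants depend only on $\cf$. Or $\Omega$ is of type (II), its affine limits lie in $\cf$, and constants may depend on $\Omega$.

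In the second case, a sequence of normalizations has a subsequence converging either to a member of $\cf$ or to an affine image of $\Omega$. So in both cases every limit has a unique complex tangent hyperplane at each boundary point, and this hyperplane touches the closure only there.

\begin{proposition}\label{P:uniform}
For $A,\eta>0$ there is $c>0$ with the following properties. Let $q\in\Omega$ and $(\zeta,\xi)\in N$, with $\norm{\zeta-q}_q\le A$.
\begin{itemize}
\item[$(a)$] If $x\in\bar\Omega$ and $\norm{x-\zeta}_q\ge\eta$, then $|\xi(x-\zeta)|\ge c\norm\xi_q^*\norm{x-\zeta}_q$.
\item[$(b)$] If $(\zeta',\xi')\in N$ and $\norm{\zeta'-\zeta}_q\le c$, then $\norm{a\xi'-\xi}^*_q\le\eta\norm\xi^*_q$ for some $a\in\C$.
\end{itemize}
\end{proposition}

\begin{proof}
In $(a)$ we may assume that $x\in\Omega$ and $\norm{x-\zeta}_q>\eta/2$, by continuity. The complex line through $x$ and $\zeta$ meets $\Omega$ in a connected set having $\zeta$ in its closure. The desired inequality is homogeneous on this line, so we may move $x$ until $\norm{x-\zeta}_q=\eta/2$.

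If either statement fails along a sequence, normalize at $q$ and pass to a limit. Failure of $(a)$ produces a tangent hyperplane touching at two points. Failure of $(b)$ produces two tangent hyperplanes at one point.
\end{proof}

\subsection{A transversal field}\label{SS:field}

We now choose $v$ and a largest scale $t_0$. There are three cases.

\emph{Bounded convex domains.} Replace $\Omega$ by its normalization at the centroid, so that $\Omega\subset-2n\Omega$. Then $\Omega$ lies in a ball of radius $C$. Otherwise some unbounded $D\in\cf$ would satisfy $\bar D\subset-2n\bar D$. Its recession cone would be a non-zero real subspace, and by Lemma \ref{L:line}$(b)$ this subspace would contain a complex line. We take $v(\zeta)=-\zeta$ and $t_0=1/2$.

\emph{Unbounded convex domains.} Slice $\Omega$ by a complex line through an interior point in a recession direction. Identify the slice with a planar domain $G\ni0$ whose recession cone is $\{|\arg z|\le\gamma\}$, $0\le\gamma\le\pi/2$. This is possible since $G$ is not a strip, by Lemma \ref{L:line}$(b)$.

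We claim that $\gamma\ge c$. If $\gamma$ is small and $s$ is large, the chord $G\cap\{\re z=s\}$ has midpoint $q$ and half-length $W$ with $W+|\im q|\le(\tan\gamma+o(1))s$. The set $G$ contains the segment $[0,q]$, the ray $q+\R_+$ and the disc of radius $W/3$ about $q$. It omits $q\pm iW$. If $\gamma\to0$ along a sequence in $\cf$, normalizing at these points $q$ gives a member of $\cf$ with a strip as a slice, contrary to Lemma \ref{L:line}$(b)$.

We take $t_0=\infty$ and let $v$ be a constant vector along the bisector. The disc $v+c\bar\D v$ lies in the recession cone, and $\xi(v)\ne0$ on $N$ by Proposition \ref{P:strict}$(a)$. It follows that $\zeta+tv+ct\D v\subset\Omega$ for $\zeta\in\cs$ and $t>0$.

\emph{Type {\rm(II)}.} We let $v$ be the inner unit normal, and take $t_0$ small.

In all cases $-\re\xi(v)\ge c|\xi(v)|>0$. For $(\zeta,\xi)\in N$ and finite $t\in(0,t_0]$ define
\begin{gather*}
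w_\zeta=-\frac{\xi}{\xi(v(\zeta))},\qquad \Delta(x,\zeta)=w_\zeta(\zeta-x),\qquad d(x,\zeta)=|\Delta(x,\zeta)|,\\
\zeta^t=\zeta+tv(\zeta),\qquad \norm\cdot_{\zeta,t}=\norm\cdot_{\zeta^t}.
\end{gather*}
By Proposition \ref{P:strict}$(b)$, $w_\zeta$ depends only on $\zeta$. We have $\zeta^t\in\Omega$, $\Delta(\zeta^t,\zeta)=t$ and
\begin{gather}
1\le\norm{tv(\zeta)}_{\zeta,t}\le C,\qquad ct\le\norm{w_\zeta}^*_{\zeta,t}\le t,\label{E:V1}\\
|\Delta(x,\zeta)+t|\ge c\,(d(x,\zeta)+t)\qquad(x\in\bar\Omega).\label{E:V2}
\end{gather}
For convex $\Omega$, \eqref{E:V2} holds because $|\arg\Delta|\le\pi-c$. For type (II) it is trivial unless $d(x,\zeta)\le2t_0$. In that case $|x-\zeta|$ is small, and \eqref{E:almost-convex} gives $\re\Delta\ge-|\Delta|/2$.

If $\Omega$ is bounded, we also have that $v$ is Lipschitz and
\begin{equation}\label{E:V3}
|v|\approx|w_\zeta|\approx1,\qquad c|X|\le\norm X_{\zeta,t}\le C|X|/t.
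\end{equation}
In this case $d\le C$. For $t_0<t\le C$ we set $\norm\cdot_{\zeta,t}=\norm\cdot_{\zeta,t_0}$. Lemmas \ref{L:scales} and \ref{L:Holder} extend to these $t$ with a change of constants.

\section{The boundary quasi-metric}\label{S:quasi}

The letter $\delta$ denotes a small positive constant less than $1$, which may decrease from line to line.

\subsection{Estimates for the kernel}

\begin{lemma}\label{L:scales}
Let $\zeta\in\cs$ and $0<s\le t\le t_0$.
\begin{itemize}
\item[$(a)$] For $\eta>0$ and $x\in\bar\Omega$, $\ \norm{x-\zeta}_{\zeta,t}\le\eta+C_\eta\,d(x,\zeta)/t$.
\item[$(b)$] $c\,(s/t)\norm X_{\zeta,s}\le\norm X_{\zeta,t}\le C(s/t)^\delta\norm X_{\zeta,s}$.
\item[$(c)$] If $y\in\cs$ and $d(y,\zeta)\le At$, then $\norm{w_y}^*_{\zeta,t}\approx t$, with constants depending on $A$.
\end{itemize}
\end{lemma}

\begin{proof}
Part $(a)$ is Proposition \ref{P:uniform}$(a)$ combined with \eqref{E:V1}.

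For $(b)$, let $s,t$ be in either order and $\norm X_{\zeta,s}<1$. The points $\zeta^s\pm X$ lie in $\Omega$ and satisfy $d(\zeta^s\pm X,\zeta)\le2s$. So $(a)$ gives $\norm X_{\zeta,t}\le\eta+2C_\eta s/t$. This yields the left inequality. It also yields $\norm X_{\zeta,t}\le\frac12\norm X_{\zeta,s}$ when $s/t$ is small, and iteration gives the right inequality.

In the bounded case, $(a)$, $(b)$ and \eqref{E:V3} imply
\begin{equation}\label{E:Euclid}
|y-\zeta|\le C\,d(y,\zeta)^\delta .
\end{equation}

For $(c)$, put $X=tv(y)$. We claim that $\norm X_{\zeta,t}\approx1$. If $v$ is constant this is \eqref{E:V1}. Otherwise $\norm{X-tv(\zeta)}_{\zeta,t}\le C|y-\zeta|\le C_At^\delta$, which proves the claim for small $t$, and \eqref{E:V3} covers the remaining $t$. Since $w_y(X)=-t$, the lower bound follows. Since $y+X\in\Omega$, the upper bound follows from Proposition \ref{P:uniform}$(a)$ at the point $y$, with $q=\zeta^t$.
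\end{proof}

If $x,y\in\cs$ and $d(x,\zeta),d(y,\zeta)\le t$, then parts $(a)$ and $(c)$ give
\[
d(x,y)\le\norm{w_y}^*_{\zeta,t}\norm{x-y}_{\zeta,t}\le Ct.
\]
Taking $x=\zeta$ shows that $d(\zeta,y)\approx d(y,\zeta)$, and the general case is then a quasi-triangle inequality. Thus $d$ is a quasi-metric on $\cs$, symmetric up to a constant factor. The balls $B(\zeta,r)=\{x\in\cs:d(x,\zeta)<r\}$ are open and bounded, and they generate the usual topology.

Let $\Gamma_\zeta$ be the space of complex linear functionals that vanish at $v(\zeta)$. The next lemma says that every small tilt of a tangent hyperplane is realized at a nearby point.

\begin{lemma}\label{L:tilt}
There are $c_1>0$ and $A_1\ge1$ with the following property. Let $g\in\Gamma_\zeta$ with $\norm g^*_{\zeta,t}\le c_1t$, and let $h\in[-c_1,c_1]$. Then for some $k\in[-1,1]$ the hyperplane
\[
\{x:(w_\zeta+g)(\zeta-x)=t(k+ih)\}
\]
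is the complex tangent hyperplane at a point of $B(\zeta,A_1t)$.
\end{lemma}

\begin{proof}
Put $\ell(x)=(w_\zeta+g)(\zeta-x)$. By Lemma \ref{L:scales}$(a)$,
\[
|\ell(x)-\Delta(x,\zeta)|\le Cc_1(t+d(x,\zeta))\qquad\text{on }\bar\Omega.
\]
Let $c_1$ be small. Then $\{x\in\bar\Omega:|\ell(x)|\le2t\}$ is compact, and $d(\cdot,\zeta)<A_1t$ on it. By \eqref{E:V2}, the hyperplane with $k=-1$ misses $\bar\Omega$. By \eqref{E:V1}, the one with $k=1$ contains the point $\zeta+(1+ih)tv(\zeta)$ of $\Omega$. Take the least $k\in[-1,1]$ for which the hyperplane meets $\bar\Omega$. Since $\ell(\Omega)$ is open, this hyperplane misses $\Omega$.
\end{proof}

\begin{lemma}\label{L:Holder}
Let $x,y,\zeta\in\cs$, with $d(x,\zeta)\le t$ and $d(y,\zeta)\le s\le t$. Then
\[
\norm{w_y-w_\zeta}^*_{\zeta,t}+|\Delta(x,y)-\Delta(x,\zeta)|+|\Delta(y,x)-\Delta(\zeta,x)|\le Ct(s/t)^\delta .
\]
\end{lemma}

\begin{proof}
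We first show that there is $H>1$ with
\begin{equation}\label{E:contraction}
\frac{\norm g^*_{\zeta,Hr}}{Hr}\le\frac12\,\frac{\norm g^*_{\zeta,r}}{r}\qquad(g\in\Gamma_\zeta,\ Hr\le t_0).
\end{equation}
Scale $g$ so that $\norm g^*_{\zeta,r}=c_1r$. By Lemma \ref{L:tilt}, $w_\zeta+g$ is proportional to $w_{y'}$ for some $y'\in B(\zeta,A_1r)$. Lemma \ref{L:scales} gives $\norm{y'-\zeta}_{\zeta,Hr}\le CH^{-\delta}$. Given $\eta$, Proposition \ref{P:uniform}$(b)$ therefore provides, for large $H$, a number $a$ with
\[
\norm{a(w_\zeta+g)-w_\zeta}^*_{\zeta,Hr}\le\eta Hr.
\]
Evaluation at $Hr\,v(\zeta)$ gives $|a-1|\le C\eta$. Hence $\norm g^*_{\zeta,Hr}\le C\eta Hr$, and a small $\eta$ gives \eqref{E:contraction}. Iterating, and using Lemma \ref{L:scales}$(b)$ between consecutive scales, we obtain
\[
\norm g^*_{\zeta,t}/t\le C(s/t)^\delta\,\norm g^*_{\zeta,s}/s\qquad(g\in\Gamma_\zeta).
\]

Now write $w_y=aw_\zeta+g$ with $g\in\Gamma_\zeta$. Then $a=1+w_y(v(y)-v(\zeta))$. So $a=1$ in the unbounded case, and $|a-1|\le Cs^\delta$ in the bounded case, by \eqref{E:Euclid}. Lemma \ref{L:scales}$(c)$ gives $\norm g^*_{\zeta,s}\le Cs$. The bound on $w_y-w_\zeta$ follows. The other two bounds follow from it, Lemma \ref{L:scales} and the identities
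\begin{align*}
\Delta(x,y)-\Delta(x,\zeta)&=\Delta(\zeta,y)+(w_y-w_\zeta)(\zeta-x),\\
\Delta(y,x)-\Delta(\zeta,x)&=w_x(\zeta-y).\qedhere
\end{align*}
\end{proof}

\subsection{The measures of a ball}

The measure of a subset of $\cs$ means that of its preimage in $N$. Recall the notation \eqref{E:gauge}.

\begin{lemma}\label{L:ball}
For $B=B(\zeta,r)$ with $r\le t_0$, we have $\lambda_v(B)\le Cr^n$ and $\alpha_v(B)\,\alpha^*_v(B)\approx r^{2n}$.
\end{lemma}

\begin{proof}
Put $t=r/A_1$ and let $T$ normalize at $\zeta^t$. On $B$, Lemma \ref{L:scales}$(c)$ shows that the factor $g$ in \eqref{E:transformation} is comparable to $t|\xi(v)|$. So the measures $\alpha,\lambda,\alpha^*$ of $T\Omega$ are comparable on $TB$ to
\[
Jt\,\alpha_v,\qquad t^{-n}\lambda_v,\qquad J^{-1}t^{-2n-1}\alpha^*_v.
\]
It suffices to bound all three measures of $TB$ from above, and the first and third from below.

The set $TB$ lies in a fixed ball, and by \eqref{E:V1} it contains all boundary points within distance $1$ of $T\zeta$. Lemma \ref{L:limits} thus gives the upper bounds and the lower bound for $\alpha$.

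For $\alpha^*$, use \eqref{E:V1} to make a further affine change of bounded distortion, after which $\zeta=0$, $\zeta^t=(0,\dots,0,1)$ and $\Delta(x,\zeta)/t=x_n$. The hyperplanes of Lemma \ref{L:tilt} become $x_n+\sum_{j<n}\gamma_jx_j=s$, with $s=k+ih$. On the part of $N$ where $|\xi_n|\ge c$, the tangent hyperplane at $(y,\xi)$ has coordinates $\gamma_j=\xi_j/\xi_n$ and $s=\xi(y)/\xi_n$. Thus
\[
ds=i\theta/\xi_n+\sum_{j<n}y_j\,d\gamma_j .
\]
Also $\omega_\xi^m$ is comparable there to the Euclidean volume form in $\gamma$, since $\omega_\xi$ is, up to sign, the pullback of the Fubini--Study form. So the Jacobian of the Lipschitz map $(\gamma,\im s)$ into $\R^{2n-1}$ is at most $C\alpha^*$. By Lemma \ref{L:tilt}, the image of this part of $\pi^{-1}(TB)$ contains a fixed box. The area formula gives $\alpha^*(TB)\ge c$.
\end{proof}

\begin{proposition}\label{P:is-pinched}
$\Omega$ is $C$-pinched, and $\pi$ is injective off a $\lambda$-null set.
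\end{proposition}

\begin{proof}
Let $E\subset\cs$ be compact and $U\supset E$ open. By the Vitali covering lemma there are disjoint balls $B_i\subset U$, of small radii $r_i$, whose fixed dilates cover $E$. By Lemma \ref{L:ball},
\[
\lambda_v(E)\le C\sum r_i^n\le C\sum\big(\alpha_v(B_i)\alpha^*_v(B_i)\big)^{1/2}\le C\big(\alpha_v(U)\alpha_v^*(U)\big)^{1/2}.
\]
By regularity, $\lambda_v(E)^2\le C\alpha_v(E)\alpha^*_v(E)$ for all bounded Borel $E\subset\cs$. The points with more than one conormal have zero area, so they form a $\lambda$-null set. Off this set $\pi$ is injective, and the inequality therefore holds for subsets of $N$. The factors in \eqref{E:gauge} cancel in the corresponding inequality for densities.
\end{proof}

\section{Boundedness}\label{S:bounded}

We may now regard $\sigma=c_n(-\xi(v))^{-n}\lambda$ as a complex measure on $\cs$. It satisfies $|\sigma|=c_n\lambda_v$ and $\LL f(z)=\int f(y)\Delta(z,y)^{-n}d\sigma(y)$. For $0<t\le t_0$ define
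\[
k_t(x,y)=(\Delta(x,y)+t)^{-n},\qquad \RR_tf(x)=\int_\cs k_t(x,y)f(y)\,d\sigma(y).
\]
By \eqref{E:V2} and Lemma \ref{L:Holder}, these bounded kernels satisfy the standard estimates uniformly in $t$. That is, $|k_t(x,y)|\le Cd(x,y)^{-n}$, and for $d(x,x')\le c\,d(x,y)$,
\begin{equation}\label{E:standard}
|k_t(x,y)-k_t(x',y)|+|k_t(y,x)-k_t(y,x')|\le C\frac{d(x,x')^\delta}{d(x,y)^{n+\delta}}.
\end{equation}

Observe that $\Delta(x^t,y)=\Delta(x,y)+t+t\,w_y(v(y)-v(x))$. In the unbounded case this gives $\LL f(x^t)=\RR_tf(x)$. In the bounded case the last term is at most $Ct\,d(x,y)^\delta$, by \eqref{E:Euclid}. After decreasing $t_0$ we get
\begin{equation}\label{E:compare}
|\LL f(x^t)-\RR_tf(x)|\le Ct^\delta\int_\cs\frac{t^{1-\delta}\,|f(y)|}{(d(x,y)+t)^{n+1-\delta}}\,d\lambda_v(y).
\end{equation}
By Lemma \ref{L:ball}, the right side is at most $Ct^\delta\norm f_\infty$.

\subsection{Cancellation}

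\begin{lemma}\label{L:cancel}
\begin{itemize}
\item[$(a)$] If $F$ is holomorphic near $\bar\Omega$ and $O(|z|^{-1})$ at infinity in $\bar\Omega$, then $\LL F=F$ in $\Omega$.
\item[$(b)$] For $x\in\cs$ and $0<t\le r\le t_0$,
\[
\Big|\int(k_t-k_r)(x,y)\,d\sigma(y)\Big|+\Big|\int(k_t-k_r)(y,x)\,d\sigma(y)\Big|\le C.
\]
Both integrals vanish if $\Omega$ is unbounded.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $\Omega$ is bounded. Then $(a)$ is \eqref{E:CF}, and the first integral is bounded by $\LL1=1$ and \eqref{E:compare}. Fix $o\in\Omega$ at distance at least $c$ from $\cs$, and put $\phi=\Delta(o,\cdot)^{-n}$. Then $|\phi|\approx1$, and $|\phi(x)-\phi(y)|\le Cd(x,y)^\delta$ by \eqref{E:Euclid} and Lemma \ref{L:Holder}. Applying \eqref{E:CF} to $k_t(\cdot,x)$ at the point $o$ gives
\[
\phi(x)\int k_t(y,x)\,d\sigma(y)=k_t(o,x)+\int k_t(y,x)\big(\phi(x)-\phi(y)\big)\,d\sigma(y)=O(1).
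\]

Now suppose $\Omega$ is unbounded. Lemma \ref{L:scales}$(a)$ shows that $1+d(z,x)\approx1+|z|$ on $\bar\Omega$ for fixed $x$. We claim that, for bounded $F$ holomorphic near $\bar\Omega$,
\begin{equation}\label{E:difference}
F(x^t)-F(x^r)=\int F(y)\,(k_t-k_r)(x,y)\,d\sigma(y).
\end{equation}
The integral converges, since the kernel is $O(d(x,y)^{-n-1})$ at infinity.

To prove the claim, normalize at $x^s$ with $s$ large, translate $x$ to $0$, and intersect the domain with the unit ball. By Lemma \ref{L:scales}$(b)$, the images of $x^t$ and $x^r$ tend to $0$ as $s\to\infty$. Apply \eqref{E:CF} to the truncated domain at these two points, and subtract. The part of the integral over the open ball tends to the right side of \eqref{E:difference}.

At a boundary point $y$ with $|y|=1$, a conormal has the form $\xi=a\xi_1+b\xi_2$ with $a,b\ge0$ and $a+b\ge1$. Here $\xi_2$ is the conormal of the ball, and $\xi_1$ is a conormal of the normalized domain; if $y$ is interior to that domain, then $a=0$. We have $\xi_2(y)=1$ and $\re\xi_1(y)\ge0$, and $|\xi_1(y)|\ge c$ by Proposition \ref{P:uniform}$(a)$. Hence $|\xi(y)|\ge c$, and the difference of the two kernels tends to zero uniformly over the sphere. The total $\lambda$-mass of the truncated domains is bounded, by Lemma \ref{L:limits}. This proves \eqref{E:difference}.

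Every point of $\Omega$ has the form $x^t$, so letting $r\to\infty$ in \eqref{E:difference} gives $(a)$. Taking $F=1$ shows that the first integral in $(b)$ vanishes. Finally, let $F=(k_t-k_r)(\cdot,x)$, which is $O(|z|^{-n-1})$. By $(a)$,
\[
s^nF(x^s)=\int F(y)\,s^nk_s(x,y)\,d\sigma(y).
\]
Letting $s\to\infty$ gives $\int F\,d\sigma=0$.
\end{proof}

\subsection{The $L^2$ estimate}

We use the following form of the local $T(b)$ theorem.

\begin{theorem}[{Christ \cite[Theorem 10]{Chr90}}]\label{T:Christ}
Let $\bm T$ be an integral operator on a space of homogeneous type $(X,d,\mu)$, whose kernel is bounded and satisfies the standard estimates. Suppose that each ball $B$ supports a function $b_B$ with
\[
\norm{b_B}_\infty+\norm{\bm Tb_B}_\infty+\norm{\bm T^{\sf T}b_B}_\infty\le C,\qquad\Big|\int b_B\,d\mu\Big|\ge c\,\mu(B),
\]
where $\bm T^{\sf T}$ is the transpose. Then $\bm T$ is bounded on $L^2(\mu)$. Its norm is controlled by $c$, $C$, the constants in the standard estimates and the structural constants of $X$.
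\end{theorem}

\begin{proposition}\label{P:L2}
We have $\lambda_v(B(\zeta,r))\approx r^n$ for $r\le t_0$, and $\sup_t\norm{\RR_t}_{L^2(\lambda_v)}\le C$.
\end{proposition}

\begin{proof}
Let $B=B(\zeta,r)$ with $r\le t_0$. Put $s=\epsilon r$ in the unbounded case, and likewise in the bounded case, with $\epsilon$ a small constant. Let $F=s/(\Delta(\cdot,\zeta)+s)$, so that $F(\zeta^s)=1/2$. By Lemma \ref{L:cancel}$(a)$ and \eqref{E:compare},
\[
\int F(y)\,k_s(\zeta,y)\,d\sigma(y)=\tfrac12+O(\epsilon^\delta).
\]
The integrand is at most $Cs\,d(y,\zeta)^{-n-1}$, so its absolute integral over $\{d(y,\zeta)\ge r/2\}$ is $O(\epsilon)$. Let $\chi$ be a Lipschitz cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and define
\[
\psi(y)=\chi\big(d(y,\zeta)/r\big)\,F(y)\,s^nk_s(\zeta,y).
\]
Fixing $\epsilon$ small enough, and using Lemma \ref{L:Holder}, we obtain
\[
|\psi|\le C\mathbf 1_B,\qquad|\psi(x)-\psi(y)|\le C\big(d(x,y)/r\big)^\delta,\qquad\Big|\int\psi\,d\sigma\Big|\ge\frac{s^n}4.
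\]
In particular $\lambda_v(B)\ge cr^n$, so $(\cs,d,\lambda_v)$ is a space of homogeneous type.

If $t\ge r$, then $|\RR_t\psi|\le Cr^{-n}\lambda_v(B)\le C$. If $t<r$, write
\begin{equation}\label{E:split}
\begin{split}
\RR_t\psi(x)=\RR_r\psi(x)&+\int(k_t-k_r)(x,y)\big(\psi(y)-\psi(x)\big)\,d\sigma(y)\\
&+\psi(x)\int(k_t-k_r)(x,y)\,d\sigma(y).
\end{split}
\end{equation}
The middle term is bounded because $|k_t-k_r|\le C\min(d^{-n},r\,d^{-n-1})$, and the last is bounded by Lemma \ref{L:cancel}$(b)$. The same argument applies to the transposed kernel.

Now apply Theorem \ref{T:Christ} to the kernel $k_t$ and the measure $\lambda_v$, with $b_B=\psi\,d\sigma/d\lambda_v$. In the bounded case, a ball of radius larger than $t_0$ uses the function of the concentric ball of radius $t_0$.
\end{proof}

\subsection{Weighted estimates}

\begin{proposition}\label{P:weighted}
Let $1<p<\infty$ and $u\in A_p(\cs,d,\lambda_v)$. For $f\in L^p(u\lambda_v)$, the functions $x\mapsto\LL f(x^t)$ converge in norm as $t\to0$. The limit defines a bounded projection $\LL$, whose norm is controlled by $p$, the $A_p$ constant of $u$ and the constants above. Its range is the closure of the functions holomorphic near $\bar\Omega$ and $O(|z|^{-n})$ at infinity.
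\end{proposition}

\begin{proof}
By Proposition \ref{P:L2} and \eqref{E:standard}, the $\RR_t$ are Calder\'on--Zygmund operators with uniform bounds. They are therefore uniformly bounded on $L^p(u\lambda_v)$; see \cite{AndVag14}. The right side of \eqref{E:compare} is at most $Ct^\delta$ times the Hardy--Littlewood maximal function of $f$, so it suffices to show that $\RR_tf$ converges.

Compactly supported $d$-H\"older functions are dense, and for these we use \eqref{E:split}. Its middle term converges by dominated convergence. Its last integral is zero in the unbounded case, and equals $1-\RR_r1(x)+O(t^\delta)$ in the bounded case. So $\RR_tf$ converges pointwise. It is dominated by a multiple of $(1+|x|)^{-n}$, which lies in $L^p(u\lambda_v)$ because it is dominated by the maximal function of the indicator of a ball. Thus $\RR_tf$ converges in norm.

By Lemma \ref{L:cancel}$(a)$, the limit operator fixes the holomorphic functions in the statement. For bounded $f$ of compact support, $\RR_sf$ is such a function, and $\RR_sf\to\LL f$ as $s\to0$. The remaining assertions follow.
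\end{proof}

\begin{lemma}\label{L:Ap}
Let $\mu$ be a Radon measure on $\cs$ with $\lambda\ll\mu$. Suppose that for all balls $B$ and all Borel $f\ge0$,
\begin{equation}\label{E:Ap}
\Big(\frac1{\lambda_v(B)}\int_Bf\,d\lambda_v\Big)^p\mu(B)\le C\int_Bf^p\,d\mu .
\end{equation}
Then $\mu=u\lambda_v$ with $u\in A_p$.
\end{lemma}

\begin{proof}
This is the classical argument of \cite[Section V.1]{Ste93}. Testing with indicators of balls shows that $\mu$ is doubling. If $E$ is compact and $\lambda$-null, then $f=\mathbf 1_{B\setminus E}$ gives $\mu(B)\le C\mu(B\setminus E)$. By the Vitali lemma, $\mu(E)\le C\mu(U\setminus E)$ for every open $U\supset E$, so $\mu(E)=0$. Thus $\mu=u\lambda_v$. Testing with $f=(u+\epsilon)^{-1/(p-1)}$ and letting $\epsilon\to0$ gives $u\in A_p$.
\end{proof}

\subsection{Proofs of the main theorems}\label{SS:proofs}

\begin{proof}[Proof of Theorem \ref{T:main}]
Conditions $(a)$ and $(b)$ are affinely invariant, with their constants. By Propositions \ref{P:bounded-flat} and \ref{P:pinched-flat}, each implies $(c)$. If $(c)$ holds, the affine limits of $\Omega$ form a flat-free closed family. Proposition \ref{P:is-pinched} then gives $(b)$, and Proposition \ref{P:weighted} gives $(d)$ with $\mu=\lambda_v$. For bounded $\Omega$ this measure is comparable to $\lambda$. Finally, $(d)$ implies $(a)$.
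\end{proof}

\begin{proof}[Proof of Theorem \ref{T:weights}]
Part $(a)$ was proved in Section \ref{S:quasi} and Proposition \ref{P:L2}. Sufficiency in $(b)$ is Proposition \ref{P:weighted}.

For necessity, let $B=B(\zeta,r)$, with $r$ small if $\Omega$ is bounded. Fix a large constant $H$. By $(a)$ there is a ball $B'=B(\zeta',r)$ with $d(\zeta',\zeta)\approx Hr$. By Lemma \ref{L:Holder}, $\Delta/\Delta(\zeta',\zeta)$ is within $1/(4n)$ of $1$ on $B'\times B$, and the same holds with the two balls exchanged. Testing $\LL$ on $f\mathbf 1_B\,d\lambda_v/d\sigma$ gives \eqref{E:Ap} with $\mu(B')$ in place of $\mu(B)$. Testing it on $\mathbf 1_{B'}\,d\lambda_v/d\sigma$ gives $\mu(B)\le C\mu(B')$. This proves \eqref{E:Ap} for such $B$. When $\Omega$ is bounded, the larger balls are handled by a fixed finite cover of $\cs$ by small balls, each of positive $\mu$-measure. Lemma \ref{L:Ap} completes $(b)$.

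For $(c)$, note that $\lambda\ll\alpha$ by \eqref{E:pinched}. Lemma \ref{L:ball} and Proposition \ref{P:L2} give
\begin{equation}\label{E:product}
\alpha_v(B)\,\alpha_v^*(B)\le C\lambda_v(B)^2
\end{equation}
for all balls. For large balls in a bounded domain, this uses only that the total masses are bounded. By pinching and the Cauchy--Schwarz inequality,
\[
\Big(\int_Bf\,d\lambda_v\Big)^2\le K^2\alpha_v^*(B)\int_Bf^2\,d\alpha_v .
\]
So $\alpha_v$ satisfies \eqref{E:Ap} with $p=2$, and Lemma \ref{L:Ap} applies.

Next put $a=d\alpha_v/d\lambda_v$, $a^*=d\alpha^*_v/d\lambda_v$ and $\vartheta=n/(n+1)$. Then $aa^*\ge K^{-2}$, and $\nu=u\lambda_v$ with $u=(a/a^*)^{\vartheta/2}$. Hence $u\le(Ka)^\vartheta$ and $u^{-1}\le(Ka^*)^\vartheta$. Writing $\langle\cdot\rangle$ for the $\lambda_v$-average over a ball, Jensen's inequality and \eqref{E:product} give
\begin{equation}\label{E:A2}
\langle u\rangle\langle u^{-1}\rangle\le\big(K^2\langle a\rangle\langle a^*\rangle\big)^\vartheta\le C .
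\end{equation}
Thus $u\in A_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:uniform}]
By Proposition \ref{P:pinched-flat}, the $K$-pinched members of $\cx$ form a flat-free closed family. For convex domains, the constants in Proposition \ref{P:weighted} and \eqref{E:A2} depend only on the family. The normalization made in Section \ref{SS:field} does not change $\norm\LL_{L^2(\nu)}$. This proves $(a)$.

For $(b)$, let $\cf$ be the closure in $\cx$ of the set of domains satisfying the hypothesis with the given $p$ and $M$. It is flat-free by Proposition \ref{P:bounded-flat}. Now apply Proposition \ref{P:is-pinched}.
\end{proof}

\section{Consequences}\label{S:consequences}

\subsection{Projective duality}

Let $\Omega$ be pinched. Let $H^2(\nu)$ be the range of $\LL$ in $L^2(\nu)$, described in Proposition \ref{P:weighted}. Put $\nu^*=(d|\sigma|/d\nu)\,|\sigma|$, so that the pairing $\int fg\,d\sigma$ identifies $L^2(\nu^*)$ isometrically with the dual of $L^2(\nu)$. Let $H^2_{\sf dual}(\nu^*)$ be the closed span in $L^2(\nu^*)$ of the functions $\Delta(z,\cdot)^{-n}$, $z\in\Omega$. These depend holomorphically on the tangent hyperplane.

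The following extends the duality theorems of \cite{Bar16} for smooth strongly $\C$-convex hypersurfaces, and of \cite{BarEdh24} for $M_\gamma$, to pinched admissible domains.

\begin{corollary}\label{C:duality}
The pairing induces an isomorphism from $H^2_{\sf dual}(\nu^*)$ onto $H^2(\nu)'$, whose inverse has norm $\norm\LL_{L^2(\nu)}$. If $\Omega$ is convex and $K$-pinched, this norm is at most $C(n,K)$.
\end{corollary}

\begin{proof}
The Leray integrals of $f$ and of its projection agree in $\Omega$. For bounded $f$ of compact support this follows by letting $s\to0$ in Lemma \ref{L:cancel}$(a)$ applied to $\RR_sf$, and it extends by continuity. So the kernel of the projection consists of those $f$ whose Leray integral vanishes in $\Omega$, and $H^2_{\sf dual}(\nu^*)$ is the annihilator of this kernel. A functional $\Lambda$ on $H^2(\nu)$ is therefore represented by exactly one element of $H^2_{\sf dual}(\nu^*)$, namely the one representing $\Lambda\circ\LL$. The supremum of $\norm{\Lambda\circ\LL}$ over $\norm\Lambda=1$ is $\norm\LL$.
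\end{proof}

\subsection{Examples}\label{SS:examples}

In the first three examples, the part of $N$ over the non-smooth points has dimension less than $2n-1$. Pinching can therefore be checked on the smooth part.

(1) The domain above $M_\gamma$ is pinched with $K=\gamma/(2\sqrt{\gamma-1})$. Write $(\zeta_1,\zeta_2)=(re^{i\phi},s+ir^\gamma)$ and take $v=(0,i)$. Then $\lambda_v$ is a multiple of $r^{\gamma-1}dr\,d\phi\,ds$, and the $d$-distance to the axis $\{r=0\}$ is $r^\gamma$. For powers of $r$ it thus suffices to check the $A_p$ condition on balls centered on the axis. We find that, for $a>-1$, $\LL$ is bounded on $L^p(M_\gamma,r^a\,dr\,d\phi\,ds)$ if and only if $a<p\gamma-1$. The case $p=2$ is due to Barrett and Edholm \cite{BarEdh24}.

(2) In any dimension, the domain $\{\sum|z_j|^{\gamma_j}<1\}$ is pinched for all real $\gamma_j>1$, since each $\beta_i$ is at most $\max_j|\gamma_j-2|/\gamma_j$. Compare \cite{Han99} for even integer exponents and \cite{BarLan09} for $n=2$.

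(3) Pinched domains can have corners. For $0<a<1$, write $z_2=re^{i\phi}$ and consider the convex domain
\[
\{|z_1|^2<r\cos(\phi/a),\ |\phi|<a\pi/2\}.
\]
Its boundary is smooth except for a corner at the origin, and $\beta_1=(1-a^2)\cos^2(\phi/a)\le1-a^2$.

(4) With $z_1=x+iy$, the domains $\{|z_2|^2+x^2+y^4<1\}$ and $\{|z_2|^2+|x|^a+y^2<1\}$, $1<a<2$, are not pinched. They are the counterexamples of \cite{LanSte19}. Theorem \ref{T:main} shows that on these domains $\LL$ is unbounded on $L^p(\mu)$ for every $1<p<\infty$ and every Radon measure $\mu$ with $\lambda\ll\mu$.

\end{document}
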